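# Poincaré Maps and Hypertranscendence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Ritt's theorem on the differential transcendence of Poincaré functions to endomorphisms of $\mathbb P^k$ in every dimension. A Poincaré map is differentially algebraic if and only if the endomorphism is a finite quotient of an étale self-map of a principal torus bundle over an abelian variety, of an explicit form. The Poincaré map is then built from exponentials and theta functions. Invariant functions on jet bundles show that the deck transformations of a suitable Poincaré map are birational. The growth of the Green current along algebraic curves then determines the deck group.

## 0. Introduction

In 1890 H. Poincaré [Po90] introduced the functions which linearize a rational map at a repelling fixed point. The exponential, the cosine and the elliptic functions are examples. In 1926 J. F. Ritt [Ri26] showed that in one variable these are essentially the only ones which satisfy an algebraic differential equation: the rational map must be conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Lattès map.

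We consider the same problem for a holomorphic endomorphism $f$ of $\mathbb P^k$ of degree $d\ge2$. At a repelling fixed point $p$ of an iterate $F=f^n$, the Poincaré–Dulac theorem gives a polynomial normal form $\Lambda$ and a holomorphic map
$$\Psi:\mathbb C^k\to\mathbb P^k,\qquad \Psi(0)=p,\qquad F\circ\Psi=\Psi\circ\Lambda,$$
which is locally invertible at $0$. We call $\Psi$ a *Poincaré map* of $f$. A meromorphic map on $\mathbb C^k$ is *differentially algebraic* if its affine coordinates and all their partial derivatives generate a field of finite transcendence degree.

For $k=1$, Becker and Bergweiler [BB95] treated the Böttcher and Abel functions. Galois-theoretic approaches to Ritt's theorem are due to Casale [Ca06] and to Di Vizio and Fernandes [DF21]. In higher dimension, the theory of Malgrange and Casale (see [Ma01], [CR08]) attaches a locally homogeneous structure to a rational map whose Galois groupoid is transitive and finite-dimensional. It remains to decide which structures occur. To our knowledge, no counterpart of Ritt's list has been published in arbitrary dimension.

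To state ours, write $\mathbb C^k=\mathbb C^a\times\mathbb C^b$, and let $G_{a,b}$ be the group of maps
$$(z,w)\longmapsto (Lz+\alpha,\ Mw+Q(z)),$$
where $L,M$ are invertible matrices and $Q$ is polynomial of degree at most $2$. A *theta lattice* is a subgroup $\Gamma_0$ with three properties:

- its elements have $L=I$, $M=I$ and $\deg Q\le1$;
- their vectors $\alpha$ form a lattice $\Pi$, and $\mathbb C^a/\Pi$ is an abelian variety;
- the elements with $\alpha=0$ are the translations of $w$ by $\mathbb Z^b$.

Then $Y=\mathbb C^k/\Gamma_0$ is a principal $(\mathbb C^*)^b$-bundle over $\mathbb C^a/\Pi$, hence an algebraic variety.

Let $\mathcal E\subset\mathbb P^k$ be the exceptional set of $f$ (see 1.1.1). We say that $f$ is of *theta type* if there are a group $\Gamma\subset G_{a,b}$, an element $\tilde f\in G_{a,b}$ and a holomorphic map $\Phi:\mathbb C^k\to\mathbb P^k$ such that:

- $\Gamma$ contains a theta lattice $\Gamma_0$ as a normal subgroup of finite index;
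- $\Phi$ induces an algebraic morphism $Y\to\mathbb P^k$ and a biholomorphism $\mathbb C^k/\Gamma\simeq\mathbb P^k\setminus\mathcal E$;
- $f\circ\Phi=\Phi\circ\tilde f$.

**Main Theorem.** *For a holomorphic endomorphism $f$ of $\mathbb P^k$ of degree at least $2$, the following are equivalent:*

(a) *some Poincaré map of $f$ is differentially algebraic;*

(b) *every Poincaré map of $f$ is differentially algebraic;*

(c) *$f$ is of theta type.*

For $k=1$ this is Ritt's list. For $k\ge2$ the variety $Y$ need not be a group: homogeneous lifts of Lattès maps (see [BL98]) lead to bundles of nonzero degree. Maps of theta type are postcritically finite, so no other endomorphism, and in particular no postcritically infinite one, has a differentially algebraic Poincaré map.

The first half of the proof is a direct version of the Malgrange–Casale construction, and is close to Gromov's theory of rigid structures [Gr88]. The second half studies the symmetries of the Green current in Poincaré coordinates. This idea comes from the work of Eremenko [Er90] and of Dinh and Sibony [DS02] on commuting maps. We use it to show that the deck group is virtually unipotent, and then to determine the moduli of the multipliers. Toric fibrations over abelian varieties also occur in [MYY24], where a log Calabi–Yau structure is assumed from the start.

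Section 1 constructs the deck transformations and proves that they are birational. Section 2 determines the deck group and its quotient. Section 3 completes the proof and gives a corollary.

## 1. Jet bundles and deck transformations

### 1.1. Background material

Let $T=\omega_{FS}+dd^cg$ be the Green current of $f$. The function $g$ is continuous and $f^*T=dT$. The measure $\mu=T^k$ gives no mass to proper analytic subsets of open sets. We write $J$ for its support and $\mathbb D$ for the unit disc.

**1.1.1. Theorem** ([BD99], [BD01], [DS10]).

(i) *If $\phi:\mathbb D\to\mathbb P^k$ is holomorphic and $\phi^*T=0$, then the family $(f^n\circ\phi)$ is normal.*

(ii) *There is a proper algebraic subset $\mathcal E=f^{-1}(\mathcal E)$ such that the preimages of every $x\notin\mathcal E$ equidistribute towards $\mu$. It lies in the critical set of an iterate, so it contains no repelling periodic point.*

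(iii) *The repelling periodic points which lie in $J$ are dense in $J$.*

**1.1.2. Theorem** ([AC08]). *Let $h$ be a dominant rational self-map of an irreducible complex variety. There is a dominant rational map $\pi$ with $\pi\circ h=\pi$ such that the orbit of a very general point is Zariski dense in its $\pi$-fibre.*

Composition with $f$ multiplies the degree of a rational function by $d$. So $f$ has no nonconstant invariant function, and its very general orbit is Zariski dense.

We now fix notation for normal forms (see [Be06]). Let $F=f^n$ have degree $D=d^n$ and a repelling fixed point with multipliers $\lambda_1,\dots,\lambda_k$. Give the coordinate $x_i$ the weight
$$\ell_i=\frac{\log|\lambda_i|}{\log D}>0,$$
and put $\delta_t=\operatorname{diag}(t^{\ell_i})$ for $t>0$. Let $G_0$ be the group of polynomial automorphisms commuting with all $\delta_t$. Let $N$ be the group of maps
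$$x_i\longmapsto x_i+(\text{terms of weight}<\ell_i).$$
Then $N$ is unipotent and $G=N\rtimes G_0$ is a linear algebraic group. Its elements have bounded degree.

The normal form $\Lambda$ commutes with $S=\operatorname{diag}(\lambda_i)$, so it belongs to $G_0$. Its Jordan decomposition gives commuting factors
$$\Lambda=\delta_DB,\qquad B=RU,$$
with $R$ diagonal unitary and $U$ unipotent. The coefficients of $U^m$ are polynomials in $m$. Hence those of $B^{\pm m}$ grow at most polynomially, and $\Lambda^{-m}\to0$ locally uniformly.

The Zariski closure of the powers of $\Lambda$ contains $S$. It therefore contains every $\delta_t$, since a relation $\prod\lambda_i^{n_i}=1$ implies $\sum n_i\ell_i=0$.

### 1.2. Invariant functions on frame bundles

Until the end of Section 2 we assume condition (a).

Let $X=\mathbb P^k$, and let $X_m$ be the variety of $m$-jets of local biholomorphisms $(\mathbb C^k,0)\to X$. We call its points *frames*. It is a principal bundle under the connected group $\mathbb G_m^{\rm jet}$ of $m$-jets of automorphisms of $(\mathbb C^k,0)$.

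Left composition with $f$ defines a dominant rational self-map $f_m$ of $X_m$, which commutes with this group. Let $\mathcal I_m\subset\mathbb C(X_m)$ be the field of $f_m$-invariant functions.

**1.2.1. Lemma.** *The numbers $\dim X_m-\operatorname{trdeg}\mathcal I_m$ are bounded.*

*Proof.* Let $\Psi$ be a differentially algebraic Poincaré map, with $F\Psi=\Psi\Lambda$. Let $Z_m$ be the Zariski closure of $\{j^m_x\Psi:x\in\mathbb C^k\}$ in the space of $m$-jets of maps $\mathbb C^k\to X$. By assumption $\dim Z_m\le r$, with $r$ independent of $m$.

Let $\phi$ be a frame of $\mathbb C^k$ at a point near $0$. Since $F^j\Psi\phi=\Psi\Lambda^j\phi$, the $F$-orbit of the frame $\Psi\phi$ lies in the image of
$$\{(\psi,h)\in Z_m\times G_0:\ \psi\text{ has source }h\phi(0)\}$$
under $(\psi,h)\mapsto\psi h\phi$. Its Zariski closure thus has dimension at most $r+\dim G_0$. The same bound holds for the $f$-orbit, which is a finite union of images of the $F$-orbit.

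The frames $\Psi\phi$ fill a Euclidean open subset of $X_m$, so they include very general frames. Theorem 1.1.2 now applies. ∎

A local holomorphic vector field $v$ on $X$ prolongs to a field $v^{(m)}$ on $X_m$. Let $\mathfrak K$ be the sheaf of fields $v$ such that $v^{(m)}I=0$ for all $m$ and all $I\in\mathcal I_m$. It is preserved by $f$ and by its inverse branches wherever $f$ is unramified.

**1.2.2. Proposition.** *On a nonempty Zariski open set $\Omega\subset X$, the sheaf $\mathfrak K$ is a local system of finite rank whose sections span the tangent bundle.*

*Proof.* Use affine coordinates, and put $\mathbb K=\mathbb C(X)$. At a frame $\xi$ over $x$, the map $v\mapsto v^{(m)}(\xi)$ identifies $m$-jets of vector fields at $x$ with $T_\xi X_m$.

The field $\mathcal I_m$ is stable under the structure group. So the span of its differentials descends to a $\mathbb K$-space $\mathcal N_m$ of linear differential operators of order at most $m$, from vector fields to functions. In other words, $\mathcal N_m\otimes\mathbb C(X_m)$ is spanned by the operators $v\mapsto v^{(m)}I$. By Lemma 1.2.1, the codimension of $\mathcal N_m$ among operators of order at most $m$ is bounded. The sheaf $\mathfrak K$ consists of the solutions of $\mathcal N=\bigcup\mathcal N_m$.

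We first show that $\mathcal N$ is stable under differentiation. Let $\nabla_j$ be the total derivative on frames with respect to the $j$-th source variable. It maps $\mathcal I_m$ into $\mathcal I_{m+1}$ and commutes with prolonged fields. For $P\in\mathcal N_m$, write $P(v)=\sum_s c_s\,v^{(m)}I_s$ with $c_s\in\mathbb C(X_m)$. Then
$$\sum_i(\nabla_jx_i)\,\partial_iP(v)=\sum_s\Big((\nabla_jc_s)\,v^{(m)}I_s+c_s\,v^{(m+1)}(\nabla_jI_s)\Big).$$
The matrix $(\nabla_jx_i)$ is invertible, so $\partial_iP\in\mathcal N_{m+1}$.

The quotient of the space of all operators by $\mathcal N$ is therefore a finite-dimensional $\mathbb K$-space with an integrable connection. Its solutions form a local system on a Zariski open set. They span the tangent bundle generically, provided that $\mathcal N$ contains no nonzero operator of order zero.

Suppose that $\mathcal N_m$ contains one. Choose a Zariski open subset of $X_m$ on which generators of $\mathcal I_m$ are regular and have constant rank. A nonzero rational $1$-form from $X$ then vanishes on their level sets, so no level set dominates $X$. But a very general $f_m$-orbit stays in this open set and lies in one level set. Its projection is Zariski dense in $X$, a contradiction. ∎

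### 1.3. Birationality of the lifts

By Theorem 1.1.1 there is a repelling periodic point $q\in J\cap\Omega$. From now on, $F,D,\Lambda,G$ and the weights refer to $q$, and $\Phi$ is a Poincaré map at $q$.

Since $\Phi=F^m\Phi\Lambda^{-m}$, the fibres of $\Phi$ are discrete. Its image is the union of the forward $F$-images of a small neighbourhood of $q$. By Theorem 1.1.1 (ii),
$$\Phi(\mathbb C^k)=\mathbb P^k\setminus\mathcal E.$$
Let $\mathfrak g$ be the finite-dimensional space $\Phi^*\mathfrak K_q$ of germs of vector fields at $0$.

**1.3.1. Lemma.** *The space $\mathfrak g$ consists of polynomial fields, is stable under $\delta_t$, and contains $E=\sum\ell_ix_i\partial_i$. On $\Phi^{-1}(\Omega)$, the map $\Phi$ is unramified and $\Phi^*\mathfrak K$ is the constant local system $\mathfrak g$.*

*Proof.* Pull back $I\in\mathcal I_m$ by $\Phi$. The result is a quotient of two polynomials in the frame coordinates, whose coefficients are power series in $x$. Its invariance under $h\in G_0$ is a countable set of polynomial conditions on $h$.

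These conditions hold for the powers of $\Lambda$, hence for every $\delta_t$. Thus $E\in\mathfrak g$, and $\delta_t$ preserves $\mathfrak g$. As $\mathfrak g$ is finite-dimensional, only finitely many weights occur in it. Each weight is carried by finitely many monomial fields, so $\mathfrak g$ consists of polynomial fields.

Remove the critical set of $\Phi$ from $\Phi^{-1}(\Omega)$. What remains is connected, and there $\Phi^*\mathfrak K=\mathfrak g$ by analytic continuation. Now let $x$ be any point of $\Phi^{-1}(\Omega)$, and let $w\in\mathfrak K_{\Phi(x)}$. For some $v\in\mathfrak g$ we have $w\circ\Phi=d\Phi(v)$ near $x$ off the critical set, hence also at $x$. The fields $w$ span the tangent space, so $d\Phi_x$ is onto. ∎

Call a germ of biholomorphism $\gamma$ between two points of $\Phi^{-1}(\Omega)$ a *lift* if $\Phi\gamma=\Phi$ or $\Phi\gamma=f\Phi$.

**1.3.2. Lemma.** *Every lift is the germ of a birational map of $\mathbb C^k$.*

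*Proof.* The fields of $\mathfrak g$ span the tangent space near $0$, hence everywhere by $\delta_t$-invariance. So
$$\iota(x)=\{v\in\mathfrak g:v(x)=0\}$$
defines a morphism from $\mathbb C^k$ to a Grassmannian.

Choose $v_i\in\mathfrak g$ with $v_i(0)=\partial_i$, and write $E(x)=\sum e_i(x)v_i(x)$ near $0$. The numbers $e_i(x)=\ell_ix_i+O(|x|^2)$ are determined by $\iota(x)$. Therefore $\iota$ is injective near $0$. It is $\delta_t$-equivariant, so it is injective everywhere.

A lift $\gamma$ induces a linear automorphism $\gamma_*$ of $\mathfrak g$. Its graph lies in the algebraic set
$$\{(x,y):\iota(y)=\gamma_*\iota(x)\}.$$
Both projections of this set are injective. The component containing the graph of $\gamma$ is therefore the graph of a birational map. ∎

## 2. The deck group

### 2.1. The Green current along algebraic curves

Put $\Theta=\Phi^*T$, so that $\Lambda^*\Theta=D\Theta$. This current has a continuous potential on $\mathbb C^k$. Hence, for a holomorphic curve $c$, the measure $c^*\Theta$ has no atoms and depends weakly continuously on $c$. Its mass on $\mathbb D$ is uniformly bounded when $c(2\mathbb D)$ stays in a fixed bounded set.

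**2.1.1. Lemma.** *If $c:\mathbb D\to\mathbb C^k$ is holomorphic, $c(0)=0$ and $c^*\Theta=0$, then $c=0$.*

*Proof.* The family $F^m\Phi c$ is normal by Theorem 1.1.1 (i), and all its members send $0$ to $q$. So they send a fixed small disc into any prescribed neighbourhood of $q$. Since $q$ is repelling, $\Phi c$ equals $q$ on that disc. Finally, $\Phi$ is injective near $0$. ∎

**2.1.2. Lemma.** *Let $c_n:\mathbb C\to\mathbb C^k$ be polynomial curves of bounded degree. If $c_n(0)$ and $\int_{\mathbb D}c_n^*\Theta$ are bounded, then the coefficients of $c_n$ are bounded.*

*Proof.* Choose a compact neighbourhood $\mathbb B$ of $0$ such that $\Lambda^{-1}\mathbb B\subset\mathbb B$. Let $m_n\ge0$ be minimal with $c_n(\overline{\mathbb D})\subset\Lambda^{m_n}\mathbb B$. If the conclusion fails, we may assume that $m_n\to\infty$.

The curves $\Lambda^{-m_n}c_n$ have bounded degree. They send $\overline{\mathbb D}$ into $\mathbb B$, but not into $\Lambda^{-1}\mathbb B$. Their values at $0$ and their masses on $\mathbb D$ tend to $0$. A limit of these curves contradicts Lemma 2.1.1. ∎

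Restricting to lines through $0$ gives the following consequence.

$(*)$ *For fixed $\kappa>0$, a family of polynomial maps $h$ of bounded degree, with $h^*\Theta=\kappa\Theta$ and $h(0)$ bounded, has bounded coefficients.*

**2.1.3. Lemma.** *Let $c$ be a $\mathbb C^k$-valued meromorphic map near $\overline{\mathbb D}$, with a pole at $0$ and no other pole. Then $c^*\Theta$ has infinite mass on $\mathbb D\setminus\{0\}$.*

*Proof.* The maps $c_m=\Lambda^{-m}c$ have a pole at $0$, of order at most some fixed $e$. They tend to $0$ uniformly on compact subsets of $\overline{\mathbb D}\setminus\{0\}$. For large $m$, let $r_m<1$ be the largest radius such that $\max_{|t|=r_m}|c_m(t)|=1$. Then $r_m\to0$. Put
$$\phi_m(s)=c_m(r_m/s)=\sum_{j\le e}a_{j,m}s^j\qquad(|s|\ge r_m).$$

Cauchy's inequalities on $|s|=1$ give $|a_{j,m}|\le1$. On $|s|=r_m$ they give $|a_{j,m}|\le\varepsilon_mr_m^{|j|}$ for $j\le0$, where $\varepsilon_m\to0$. So a subsequence converges on $\mathbb C^*$ to a polynomial $\phi$ with $\phi(0)=0$ and $\max_{|s|=1}|\phi|=1$.

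If $c^*\Theta$ had finite mass, the mass of $\phi_m^*\Theta$ would be $O(D^{-m})$. Then $\phi^*\Theta=0$, which contradicts Lemma 2.1.1. ∎

Let $\Gamma$ be the group of polynomial automorphisms $\gamma$ with $\Phi\gamma=\Phi$. For $\gamma\in G$, write $\gamma_0$ for its image in $G_0$. Fix a sequence $m_j\to\infty$ with $R^{m_j}\to I$.

**2.1.4. Proposition.** *Every lift belongs to $G$. The group $\Gamma$ is discrete in $G$ and acts simply transitively on each fibre of $\Phi$ over $\Omega\setminus\mathcal E$. For $\gamma\in\Gamma$,*
$$\Lambda^{-m_j}\gamma\Lambda^{m_j}\longrightarrow\gamma_0,$$
*and $\gamma_0$ lies in the compact group $K=\{h\in G_0:h^*\Theta=\Theta\}$.*

*Proof.* A lift $\gamma$ is birational and satisfies $\gamma^*\Theta=\kappa\Theta$, with $\kappa=1$ or $d$. If $\gamma$ had a pole, its restriction to a small disc through a general point of the polar set would contradict Lemma 2.1.3. The same holds for $\gamma^{-1}$. So $\gamma$ is a polynomial automorphism.

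By $(*)$, the maps $h_m=\Lambda^{-m}\gamma\Lambda^m$ are bounded for $m\ge0$. Hence the coefficients of
$$\delta_D^{-m}\gamma\,\delta_D^m=B^mh_mB^{-m}$$
grow at most polynomially. On the left, a monomial of weight $\sigma$ in the $i$-th component of $\gamma$ is multiplied by $D^{m(\sigma-\ell_i)}$. Only weights $\sigma\le\ell_i$ can therefore occur. The same is true for $\gamma^{-1}$, so $\gamma\in G$.

Any two points in a fibre over $\Omega$ are related by a unique lift of the identity. This gives simple transitivity. Discreteness follows, because $\Phi^{-1}(q)$ is discrete.

For $\gamma\in\Gamma$, the maps $\delta_D^{-m}\gamma\,\delta_D^m$ converge exponentially fast to $\gamma_0$. Thus $h_m=B^{-m}\gamma_0B^m+o(1)$. It follows that $U^{-m}\gamma_0U^m$ is bounded. It is polynomial in $m$, so it equals $\gamma_0$. Hence $h_{m_j}\to\gamma_0$, and $\gamma_0$ preserves $\Theta$. The group $K$ is closed, and it is compact by $(*)$. ∎

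### 2.2. The unipotent subgroup

The relation $F\Phi=\Phi\Lambda$ gives $\Lambda\Gamma\Lambda^{-1}\subset\Gamma$. A general fibre of $F\Phi$ is one free orbit of $\Lambda^{-1}\Gamma\Lambda$. It is also the union of $D^k$ free orbits of $\Gamma$. Therefore
$$[\Gamma:\Lambda\Gamma\Lambda^{-1}]=D^k.\tag{1}$$

Let $\overline\Gamma$ be the Zariski closure of $\Gamma$ in $G$. It is normalized by $\Lambda$. Let $\overline\Gamma{}^{\,0}$ be its identity component, and put $\Gamma_0=\Gamma\cap\overline\Gamma{}^{\,0}$.

**2.2.1. Proposition.** *The group $\overline\Gamma{}^{\,0}$ is unipotent, its orbit through $0$ is open, and $\Gamma_0\subset N$.*

*Proof.* By Zassenhaus' lemma [Ra72, Ch. VIII], the identity of $G$ has an open neighbourhood $\mathcal O$ such that every discrete group generated by elements of $\mathcal O$ lies in a connected nilpotent Lie subgroup.

Let $\Gamma_1$ be generated by the $\gamma\in\Gamma$ with $\gamma_0\in\mathcal O$. It has finite index, because $K$ is compact. By Proposition 2.1.4, any finite set of these generators is conjugated into $\mathcal O$ by some $\Lambda^{m_j}$. So all finitely generated subgroups of $\Gamma_1$ are nilpotent of class at most $\dim_{\mathbb R}G$. Hence $\Gamma_1$ and $\overline\Gamma{}^{\,0}$ are nilpotent.

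The orbit $\overline\Gamma\cdot0$ contains
$$\Lambda^{-m}\Gamma\cdot0=\Phi^{-1}(F^{-m}(q))$$
for every $m$. By Theorem 1.1.1 (ii), its closure contains the part of $\Phi^{-1}(J)$ near $0$. This set lies in no hypersurface, since $q\in J$. Thus the orbit is Zariski dense, and $\overline\Gamma{}^{\,0}\cdot0$ is open.

A connected nilpotent algebraic group is the product of a unipotent group and its unique maximal torus. Here the torus is conjugate into $G_0$, so it has a fixed point in $\mathbb C^k$. Its fixed set is closed and invariant under $\Lambda^{\pm1}$, hence contains $0$. The fixed set is also $\overline\Gamma$-invariant, so it is all of $\mathbb C^k$. The torus is therefore trivial.

Finally, for $\gamma\in\Gamma_0$ the element $\gamma_0$ is unipotent and lies in a compact group. Hence $\gamma_0=I$. ∎

We use the following facts of Malcev's theory [Ra72, Ch. II]. The discrete group $\Gamma_0\subset N$ is a cocompact lattice in a unique closed connected real subgroup $H$. The Lie algebra $\mathfrak h$ has a rational structure spanned by $\log\Gamma_0$. For a rational ideal, $\Gamma_0$ induces lattices in the corresponding subgroup and quotient group.

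By (1), the group $\Lambda\Gamma_0\Lambda^{-1}$ has index $D^k$ in $\Gamma_0$. So $\Lambda$ normalizes $H$ and acts rationally on $\mathfrak h$. Comparing covolumes gives
$$|\det(\Lambda_*|\mathfrak h)|=D^k.\tag{2}$$

Conjugation by $\Lambda^{-1}$ contracts $N$. The union of the lattices $\Lambda^{-m}\Gamma_0\Lambda^m$ is therefore dense in $H$. Each of them preserves $\Theta$, so *$H$ preserves $\Theta$*.

### 2.3. Computation of the weights

Let $V_\ell\subset\mathbb C^k$ be the coordinate subspace of weight $\ell$. Splitting $\mathfrak h$ according to the moduli of the eigenvalues of $\Lambda_*$ gives
$$\mathfrak h=\bigoplus_{\ell>0}\mathfrak h_\ell,\qquad (\delta_t)_*v=t^\ell v\quad(v\in\mathfrak h_\ell).$$

Evaluation at $0$ maps $\mathfrak h_\ell$ into $V_\ell$. It is injective: if $v(0)=0$, then $\exp(sv)$ is bounded for real $s$ by $(*)$, and polynomial in $s$, so $v=0$. The image of $\mathfrak h_\ell$ spans $V_\ell$ over $\mathbb C$. Indeed $\exp(\mathfrak h+i\mathfrak h)$ contains $\overline\Gamma{}^{\,0}$, whose orbit through $0$ is open.

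**2.3.1. Proposition.** *All weights are equal to $1/2$ or $1$. Evaluation at $0$ identifies $\mathfrak h_{1/2}$ with $V_{1/2}$, and $\mathfrak h_1$ with a real form of $V_1$.*

*Proof.* Take $0\ne v\in\mathfrak h_\ell$, and put
$$c(\zeta)=\exp(\zeta v)(0),\qquad \nu=c^*\Theta.$$
We have $c(D^{m\ell}\zeta)=\delta_D^mc(\zeta)$. Fix $\varepsilon>0$, put $j=\lceil\varepsilon m\rceil$, and write
$$\delta_D^m=\Lambda^{m+j}\circ(\delta_D^{-j}B^{-m-j}).$$
The map in parentheses tends to $0$ locally uniformly. So $\nu(D^{m\ell}\mathbb D)=O(D^{m+j})$. As $\varepsilon$ is arbitrary,
$$\nu(r\mathbb D)\le r^{1/\ell+o(1)}\qquad(r\to\infty).\tag{3}$$

The measure $\nu$ is nonzero by Lemma 2.1.1. It is invariant under real translations, because $H$ preserves $\Theta$. Its mass therefore grows at least linearly, and (3) gives $\ell\le1$.

Suppose now that $\ell>1/2$. Then $[\mathfrak h_\ell,\mathfrak h_\ell]\subset\mathfrak h_{2\ell}=0$. Assume that some $v'\in\mathfrak h_\ell$ satisfies $v'(0)=iv(0)$. The field $v'-iv$ commutes with $v$ and vanishes at $0$, so it vanishes along $c$. Then $\nu$ is also invariant under imaginary translations. Its mass grows like $r^2$, which contradicts (3). Thus the image of $\mathfrak h_\ell$ is a real form of $V_\ell$.

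We have shown that
$$\dim_{\mathbb R}\mathfrak h_\ell\le2\dim_{\mathbb C}V_\ell\quad(\ell\le\tfrac12),\qquad \dim_{\mathbb R}\mathfrak h_\ell=\dim_{\mathbb C}V_\ell\quad(\tfrac12<\ell\le1).$$
Equation (2) now gives
$$k=\sum_\ell\ell\,\dim_{\mathbb R}\mathfrak h_\ell\le\sum_\ell\dim_{\mathbb C}V_\ell=k.$$
Equality must hold in every term, which is the assertion. ∎

### 2.4. Algebraicity of the quotient

Let $z\in\mathbb C^a$ and $w\in\mathbb C^b$ be the coordinates of weights $1/2$ and $1$. Then $G=G_{a,b}$. The group $N$ consists of the maps with $L=I$, $M=I$ and $\deg Q\le1$. The fields of $\mathfrak h_1$ are constant fields in the variables $w$.

The ideal $\mathfrak h_1$ is rational. To see this, let $\lambda$ be an eigenvalue of $\Lambda_*|\mathfrak h$ of modulus $D$. Since $\bar\lambda=D^2/\lambda$, the set of its Galois conjugates is stable under $x\mapsto D^2/x$. A conjugate of modulus $D^{1/2}$ would give an eigenvalue of modulus $D^{3/2}$, which is impossible. So $\mathfrak h_1$ is the kernel of a rational polynomial in $\Lambda_*$.

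After a linear change of $w$, we therefore have $\Gamma_0\cap\exp\mathfrak h_1=\mathbb Z^b$. The image $\Pi$ of $\Gamma_0$ in $\mathbb C^a$ is a lattice. Hence $Y=\mathbb C^k/\Gamma_0$ is a principal $(\mathbb C^*)^b$-bundle over the compact complex torus $A=\mathbb C^a/\Pi$. Let $\overline Y$ be the associated $(\mathbb P^1)^b$-bundle.

**2.4.1. Proposition.** *The map $Y\to\mathbb P^k$ induced by $\Phi$ extends meromorphically to $\overline Y$.*

*Proof.* The map $B$ acts linearly on $V_1=\{z=0\}$. For $x\in\mathbb R^b$, let $\nu$ be the pull-back of $\Theta$ by $\zeta\mapsto\zeta x$. It is invariant under real translations, so $\nu(r\mathbb D)=O(r)$ as $r\to0$. The curves
$$\zeta\longmapsto\zeta B^mx=\Lambda^m(D^{-m}\zeta x)$$
thus have bounded mass on $\mathbb D$. By Lemma 2.1.2, the sequence $B^mx$ is bounded. It follows that $B|V_1$ is diagonalizable, with eigenvalues of modulus $1$. In particular its negative powers are bounded too.

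Consider a coordinate line $\zeta\mapsto w_0+\zeta e_j$ in $V_1$. Its mass on $D^m\mathbb D$ is $D^m$ times the mass on $\mathbb D$ of
$$\zeta\longmapsto B^{-m}(D^{-m}w_0+\zeta e_j).$$
These curves form a bounded family, so the line has mass $O(r)$ on $r\mathbb D$. An element of $H$ carries $V_1$ to any given fibre $\{z\}\times\mathbb C^b$, and acts on $w$ there by a translation. The estimate therefore holds on every line parallel to a $w$-axis.

Since $T-\omega_{FS}$ has a bounded potential, Jensen's formula shows that $\Phi$ has Nevanlinna characteristic $O(r)$ on each such line. A nonconstant $1$-periodic meromorphic function with this growth takes each value only finitely often in a period strip. By Picard's theorem it is rational in $e^{2\pi i\zeta}$.

We now apply Levi's extension theorem [Si74]: a meromorphic function on $\mathbb D^{k-1}\times(\mathbb D\setminus\{0\})$ which extends meromorphically on almost every vertical disc extends meromorphically to $\mathbb D^k$. Hence the affine coordinates of $\Phi$ extend across the smooth part of $\overline Y\setminus Y$. They then extend across the rest, which has codimension at least $2$. ∎

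## 3. Proof of the Main Theorem

**(a) implies (c).** By Proposition 2.4.1, there is a dominant meromorphic map $\overline Y\dashrightarrow\mathbb P^k$. So $\overline Y$ is Moishezon. Its image $A$ is then Moishezon as well, hence an abelian variety. Thus $\Gamma_0$ is a theta lattice, $\overline Y$ is projective, and $Y\to\mathbb P^k$ is an algebraic morphism.

The map
$$\mathbb C^k/\Gamma=Y/(\Gamma/\Gamma_0)\longrightarrow\mathbb P^k\setminus\mathcal E$$
is onto and has discrete fibres, so it is open. It is injective over $\Omega$ by Proposition 2.1.4. It is therefore injective everywhere, and biholomorphic. The same proposition provides $\tilde f\in G_{a,b}$ with $f\Phi=\Phi\tilde f$. So $f$ is of theta type.

**(c) implies (b).** Let $\Phi,\Gamma,\tilde f$ be as in the definition of theta type. We first check that $\Phi$ is differentially algebraic.

The field $\mathbb C(Y)$ is generated by the abelian functions of $z$ and by functions
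$$t_j=e^{2\pi iw_j}/\theta_j(z),\qquad 1\le j\le b,$$
where the $\theta_j$ are meromorphic theta functions. The second derivatives of $\log\theta_j$ are abelian functions. Adjoining the finitely many functions $\partial_i\log\theta_j$ to $\mathbb C(Y)$ thus gives a field stable under all partial derivatives, as required.

Now let $\Psi$ be a Poincaré map at any repelling periodic point $p$, with $F\Psi=\Psi\Lambda$ and $F=f^n$. Since $p\notin\mathcal E$, we may choose $x_0\in\Phi^{-1}(p)$. The fibres of $\Phi$ are $\Gamma$-orbits, so some $\Lambda'=\gamma\tilde f^{\,n}$ with $\gamma\in\Gamma$ fixes $x_0$.

The germ $h=\Psi^{-1}\Phi$ at $x_0$ is finite, and $h\Lambda'=\Lambda h$. Because $h$ is finite and $0$ is repelling for $\Lambda$, the point $x_0$ is repelling for $\Lambda'$. The iterates of $\Lambda$ have bounded degree, so the components of $h$ are killed by $P(\Lambda'^*)$ for some nonzero polynomial $P$.

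We claim that $h$ is polynomial. Let $\mathfrak m$ be the maximal ideal at $x_0$. For large $e$, no root of $P$ is an eigenvalue of $\Lambda'^*$ on any $\mathfrak m^j/\mathfrak m^{j+1}$ with $j\ge e$. Thus $P(\Lambda'^*)$ is injective on $\mathfrak m^e$.

Since $\Lambda'\in G_{a,b}$, the polynomial ring is a union of finite-dimensional $\Lambda'^*$-stable spaces. The surjection $\mathbb C[x]\to\mathcal O_{x_0}/\mathfrak m^e$ is therefore onto on each generalized eigenspace. So each component of $h$ is congruent modulo $\mathfrak m^e$ to a polynomial killed by a power of $P(\Lambda'^*)$. By injectivity, it equals that polynomial.

On an open set, $\Psi$ is thus the composition of $\Phi$ with a branch of the algebraic map $h^{-1}$. By the chain rule, $\Psi$ is differentially algebraic.

**(b) implies (a)**, because repelling periodic points exist. ∎

**3.1. Corollary.** *Suppose that the critical values of the iterates of $f$ are Zariski dense in $\mathbb P^k$. Then no Poincaré map $\Psi$ of $f$ is differentially algebraic.*

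*Suppose moreover that no iterate of $f$ is semiconjugate, by a dominant rational map, to a rational self-map of a variety of dimension between $1$ and $k-1$. Then $h\circ\Psi$ is not differentially algebraic for any nonconstant rational function $h$ on $\mathbb P^k$.*

*Proof.* For a map of theta type we have $f^n\Phi=\Phi\tilde f^{\,n}$. All critical values of all iterates then lie in the union of $\mathcal E$ and the branch locus of $Y\to\mathbb P^k$. This proves the first assertion.

The rational functions $h$ for which $h\circ\Psi$ is differentially algebraic form a field. It is stable under $F^*$, because $h\circ F\circ\Psi=h\circ\Psi\circ\Lambda$. Under the second assumption its transcendence degree is $0$ or $k$. In the latter case the coordinates of $\Psi$ would be algebraic over differentially algebraic functions, so $\Psi$ would be differentially algebraic. This contradicts the first assertion. ∎
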